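\documentclass[a4paper,11pt]{article}
\usepackage{amsmath,amsthm,amssymb}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem*{thmA}{Theorem A}
\newtheorem*{thmB}{Theorem B}
\newtheorem*{corC}{Corollary C}
\newtheorem*{thmD}{Theorem D}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{question}{Question}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\C}{\mathbb C}
\newcommand{\Sph}{\mathbb S}
\newcommand{\II}{\mathrm{II}}
\newcommand{\Hess}{\operatorname{Hess}}
\newcommand{\Nm}{\operatorname{Nm}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}

\begin{document}

\begin{center}
\textbf{\large Partially hyperbolic geodesic flows on manifolds without Anosov metrics}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
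\end{center}

\begin{abstract}
We construct closed four-manifolds with nontrivial second homotopy group which carry a $C^2$-open set of metrics whose geodesic flows are partially hyperbolic and topologically mixing. Every metric on these manifolds has conjugate points, so none is Anosov. The examples are obtained from complex hyperbolic orbifolds by replacing the singular points with pieces of a complex quadric. We also prove that a closed K\"ahler manifold with holomorphic sectional curvature in $(-2,-1]$ has a partially hyperbolic geodesic flow, and that this pinching is optimal.
\end{abstract}

\tableofcontents

\section{Introduction}

Geodesic flows in negative curvature are the oldest source of uniformly hyperbolic dynamics \cite{An}. Conversely, the Anosov property restricts the underlying manifold. By a theorem of Klingenberg \cite{Kl}, a closed manifold with Anosov geodesic flow has no conjugate points. Its universal cover is therefore diffeomorphic to Euclidean space, its higher homotopy groups vanish, and none of its closed geodesics is contractible.

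Partial hyperbolicity weakens the Anosov condition. Besides a contracted and an expanded subbundle it allows a central one, on which the dynamics is only required to be slower. The first partially hyperbolic geodesic flows which are not Anosov were found by Carneiro and Pujals \cite{CP1}, who deformed a locally symmetric metric of nonconstant negative curvature near a closed geodesic. With deformations of the same kind, de Jesus, Pi\~neyr\'ua and Roma\~na obtained an ergodic and mixing example without conjugate points \cite{JPR1}. More recently they found a $C^2$-open set of transitive examples with conjugate points \cite{JPR2}.

As far as we know, all previous examples live on manifolds which also admit negative curvature. They leave open whether the topological part of Klingenberg's theorem extends to partial hyperbolicity. We show that it does not.

\begin{thmA}
There are closed manifolds which admit a partially hyperbolic geodesic flow and admit no Anosov geodesic flow.
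\end{thmA}

The complete statement is the following.

\begin{thmB}
There are infinitely many closed four-manifolds $M$, pairwise not homotopy equivalent, with the following properties.
\begin{itemize}
\item[i.] There is a metric $g$ on $M$ with a totally geodesic round $2$-sphere which is not null-homotopic. In particular $\pi_2(M)\neq0$.
\item[ii.] For every smooth metric in a $C^2$-neighborhood of $g$, the geodesic flow is partially hyperbolic and topologically mixing.
\end{itemize}
\end{thmB}

\begin{corC}
There is a closed manifold on which every metric has conjugate points, and which has a nonempty $C^2$-open set of metrics with partially hyperbolic and topologically mixing geodesic flow. Some of these metrics have contractible closed geodesics.
\end{corC}

\begin{remark}
The criterion for robust transitivity in \cite{JPR2} starts from an expansive metric without conjugate points, so it cannot be applied to these manifolds. Our argument also gives mixing in place of transitivity. Ergodic geodesic flows on manifolds which are not aspherical are known, for instance on products of spheres \cite{BGR}. The point here is partial hyperbolicity and robustness.
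\end{remark}

Partial hyperbolicity comes from a curvature criterion which holds in every even dimension.

\begin{thmD}
Let $M$ be a closed K\"ahler manifold of complex dimension $n\geq2$ whose holomorphic sectional curvature satisfies $-2<H\leq-1$. Then its geodesic flow is partially hyperbolic, with $\dim E^s=\dim E^u=1$. For every $n\geq 2$, the conclusion can fail if $-2\leq H\leq-1$.
\end{thmD}

\begin{remark}
If $-\frac32\leq H\leq-1$, the sectional curvature is nonpositive (see \cite{CLMS}), and the manifold is aspherical. Our construction uses the room between $-\frac32$ and $-2$.
\end{remark}

\begin{remark}
We prove Theorem B only in dimension four. We do not obtain a simply connected example, and we do not prove ergodicity. See section \ref{s.further}.
\end{remark}

The proof of Theorem B has the following steps.
\begin{itemize}
\item[1.] We prove Theorem D in a form which allows a small error in the K\"ahler condition (section \ref{s.pinch}).
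\item[2.] We show that a quadric in the complex hyperbolic $3$-ball satisfies this criterion and contains a totally geodesic sphere (section \ref{s.quadric}).
\item[3.] We deform the end of the quadric slowly, until it becomes the end of $\C H^2/\{\pm1\}$ (section \ref{s.end}).
\item[4.] We find compact complex hyperbolic orbifolds whose singular points are of this type and far apart, and we insert the quadric at each of them (section \ref{s.example}).
\item[5.] We show that strong unstable curves contain points whose orbits avoid the inserted pieces, and that such orbits can be joined to one another. This gives mixing (section \ref{s.mix}).
\end{itemize}

Several ingredients have precedents. Quadratic forms of the shape used in step 1 were applied to geodesic flows in \cite{CP2}, following Lewowicz and Wojtkowski \cite{W}. The curvature conditions there concern an eigenspace of the Jacobi operator, whereas our distinguished direction need not be an eigenvector. The slow interpolation of step 3 is in the spirit of Gromov and Thurston \cite{GT}. Almost K\"ahler smoothings of the same singularities were studied by Vernier \cite{V}, for another curvature problem. The idea that every strong leaf should meet a hyperbolic part of the dynamics comes from \cite{BD}, \cite{PS}, and was used for geodesic flows in \cite{JPR2}.

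Section \ref{s.prelim} fixes notation. Section \ref{s.pinch} proves Theorem D. Sections \ref{s.model} and \ref{s.example} contain the construction and prove Theorem A. Section \ref{s.mix} completes the proofs of Theorem B and Corollary C. The last section lists open questions.

\section{Preliminaries}\label{s.prelim}

\subsection{Geodesic flows}

Our reference is \cite{P}. Metrics are smooth, and the space of metrics has the $C^2$ topology. The geodesic flow $\phi_t$ acts on the unit tangent bundle $UM$, which carries the Sasaki metric. Unit tangent bundles of nearby metrics are identified by rescaling.

The flow preserves the Liouville measure and the contact structure $S(v)=v^\perp\times v^\perp$, together with its symplectic form $\Omega$. For $\zeta=(\xi,\eta)\in S(v)$ we have $d\phi_t\zeta=(\xi(t),\xi'(t))$, where
$$\xi''=\mathcal T_{\phi_tv}\,\xi,\qquad \xi(0)=\xi,\qquad \xi'(0)=\eta .$$
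Here $\mathcal T_v$ is the symmetric operator on $v^\perp$ with $\ip{\mathcal T_vw}{w}=-K(v,w)$ for unit vectors $w$. The flip $v\mapsto-v$ conjugates $\phi_t$ to $\phi_{-t}$.

The flow is \emph{topologically mixing} if, for all nonempty open sets $U,V\subset UM$, we have $\phi_t(U)\cap V\neq\emptyset$ for all large $t$.

\subsection{Partial hyperbolicity}

\begin{definition}
The geodesic flow is \emph{partially hyperbolic} if there are a continuous invariant splitting $S=E^s\oplus E^c\oplus E^u$ into nontrivial subbundles and constants $\lambda>\mu>0$, $C>0$ such that, for $t\geq0$,
$$\|d\phi_t|_{E^s}\|\leq Ce^{-\lambda t},\qquad \|d\phi_{-t}|_{E^u}\|\leq Ce^{-\lambda t},\qquad \|d\phi_{\pm t}|_{E^c}\|\leq Ce^{\mu t}.$$
\end{definition}

The bundles $E^s$ and $E^u$ are tangent to invariant foliations $W^{ss}$ and $W^{uu}$, whose leaves are injectively immersed Euclidean spaces \cite{HPS}. The growth rates show that $E^u$ is $\Omega$-orthogonal to $E^u\oplus E^c$. Hence $\Omega$ pairs $E^u$ and $E^s$ nondegenerately.

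\subsection{Complex hyperbolic space}

We realize $\C H^n$ as the unit ball of $\C^n$ with the metric
$$g_0=\frac{4}{\Delta^2}\left(\Delta\,|dz|^2+|\ip{dz}{z}|^2\right),\qquad \Delta=1-|z|^2 .$$
Its holomorphic sectional curvature is $-1$, and its sectional curvatures lie in $[-1,-\frac14]$.

\section{Holomorphic pinching and partial hyperbolicity}\label{s.pinch}

Let $\mathcal K_\delta$ be the set of algebraic K\"ahler curvature tensors on $\C^n$ whose holomorphic sectional curvatures lie in $[-1-\delta,-1]$. This set is compact, since $H$ determines the tensor by polarization.

\begin{definition}
An almost Hermitian structure $(g,J)$ is \emph{$(\delta,\epsilon)$-pinched} if at every point $|\nabla J|<\epsilon$ and the curvature tensor, written in a unitary frame, is at distance less than $\epsilon$ from $\mathcal K_\delta$.
\end{definition}

For a unit vector $v$ and $\xi\in v^\perp$, write $\xi=\xi_AJv+\xi_B$, with $\xi_A\in\R$ and $\xi_B\perp v,Jv$.

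\begin{proposition}\label{p.ph}
Let $n\geq2$ and $0\leq\delta<1$. There are $\epsilon,\rho,\kappa>0$ and $C_0\geq1$, depending only on $n$ and $\delta$, with the following property. The geodesic flow of every closed $(\delta,\epsilon)$-pinched $2n$-manifold is partially hyperbolic with $\dim E^s=\dim E^u=1$, and every $\zeta=(\xi,\eta)\in E^u$ satisfies
\begin{equation}\label{e.Eu}
|d\phi_{-t}\zeta|\leq C_0e^{-\rho t}|\zeta|\quad(t\geq0),\qquad \xi_A\eta_A\geq\kappa|\zeta|^2 .
\end{equation}
\end{proposition}

\subsection{The Jacobi operator}

Fix $\rho>0$ with $\frac14+\frac34\delta<\rho^2<1$. For a tensor in $\mathcal K_\delta$, write
$$\mathcal T_v=\begin{bmatrix}a&b^T\\ b&D\end{bmatrix}$$
with respect to $\R Jv\oplus\{v,Jv\}^\perp$, and put $N=\rho^2-D$.

\begin{lemma}\label{l.alg}
We have $a>\rho^2$, the operator $N$ is positive definite, and
$$\|N\|+\frac{|b|^2}{a-\rho^2}<4\rho^2 .$$
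\end{lemma}

\begin{proof}
Write $-H=1+h$. Then $h$ is a function of the direction with values in $[0,\delta]$, and $a=1+h(v)$. Let $w\perp v,Jv$ be a unit vector. The polarization formula for K\"ahler curvature tensors \cite{BG} gives
$$-K(v,w)=\tfrac14+\tfrac18\big[3h(v+Jw)+3h(v-Jw)-h(v+w)-h(v-w)-h(v)-h(w)\big].$$
So $\frac14-\frac12\delta\leq D\leq\frac14+\frac34\delta$. Hence $N>0$ and $\|N\|\leq\rho^2-\frac14+\frac12\delta$.

The function $f(\theta)=h(\cos\theta\,v+\sin\theta\,w)$ is a trigonometric polynomial of degree at most four. The K\"ahler symmetries give $f'(0)=4\ip{b}{Jw}$. Bernstein's inequality, applied to $f-\delta/2$, gives $|f''|\leq8\delta$. Since $f\geq0$, Taylor's formula yields $f'(0)^2\leq16\,\delta f(0)$. Thus
$$|b|^2\leq\delta h(v)\leq\delta(a-\rho^2).$$
The expression in the statement is therefore at most $\rho^2-\frac14+\frac32\delta$. This is less than $4\rho^2$, because $3\rho^2>\frac34+\frac94\delta$.
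\end{proof}

\subsection{A quadratic form}

On $S$ consider the form
$$Q(\xi,\eta)=\xi_A\eta_A-\frac1{2\rho}\left(|\eta_B|^2+\rho^2|\xi_B|^2\right).$$
It is nondegenerate and has exactly one positive direction.

\begin{lemma}\label{l.Q}
There are $\epsilon,k_0>0$, depending only on $n$ and $\delta$, such that on a $(\delta,\epsilon)$-pinched manifold $Q'-2\rho Q\geq k_0|\zeta|^2$ along every orbit of $d\phi_t$ in $S$.
\end{lemma}

\begin{proof}
Suppose first that $\nabla J=0$ and that the curvature tensor is in $\mathcal K_\delta$. The Jacobi equation is
$$\xi_A'=\eta_A,\quad \eta_A'=a\xi_A+\ip{b}{\xi_B},\quad \xi_B'=\eta_B,\quad \eta_B'=\xi_Ab+D\xi_B .$$
Put $p=\eta_B-\rho\xi_B$ and $m=(a-\rho^2)\xi_A^2+\ip{N\xi_B}{\xi_B}$. Substitution gives
\begin{equation}\label{e.Q}
Q'-2\rho Q=(\eta_A-\rho\xi_A)^2+m+|p|^2+\frac1\rho\ip{N\xi_B-\xi_Ab}{p}.
\end{equation}
By the Cauchy--Schwarz inequality,
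$$|N\xi_B-\xi_Ab|^2\leq\Big(\|N\|+\frac{|b|^2}{a-\rho^2}\Big)m .$$
By Lemma \ref{l.alg}, the last term of (\ref{e.Q}) has absolute value at most $\theta(m+|p|^2)$ for some $\theta<1$. So (\ref{e.Q}) is positive definite. By compactness of $\mathcal K_\delta$, it is bounded below by $2k_0|\zeta|^2$ for a uniform $k_0>0$.

In general, both the derivative $(\nabla_vJ)v$ of $Jv$ and the error in $\mathcal T_v$ are $O(\epsilon)$. They change (\ref{e.Q}) by $O(\epsilon)|\zeta|^2$, which is harmless for small $\epsilon$.
\end{proof}

\subsection{Proof of Proposition \ref{p.ph} and Theorem D}

\begin{proof}[Proof of Proposition \ref{p.ph}]
Put $\zeta_t=e^{-\rho t}d\phi_t\zeta$. By Lemma \ref{l.Q},
$$\frac d{dt}Q(\zeta_t)\geq k_0|\zeta_t|^2\geq 2k_1|Q(\zeta_t)|$$
for a uniform $k_1\in(0,\rho)$. The curvature is uniformly bounded, so integration over intervals of length one gives a uniform $\kappa>0$ with
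$$Q(\zeta_t)-Q(\zeta_{t-1})\geq\kappa|\zeta_t|^2,\qquad Q(\zeta_{t+1})-Q(\zeta_t)\geq\kappa|\zeta_t|^2 .$$

Let $E^u$ be the set of $\zeta$ with $Q(\zeta_t)\geq0$ for all $t\leq0$. For such $\zeta$ and $t\leq0$,
$$\kappa|\zeta_t|^2\leq Q(\zeta_t)\leq e^{2k_1t}Q(\zeta).$$
This proves (\ref{e.Eu}). If instead $Q(\zeta_t)<0$ for some $t$, then $-Q(\zeta_t)$ grows exponentially as $t\to-\infty$. So $E^u$ is exactly the set of $\zeta$ for which $\zeta_t$ is bounded in the past. It is therefore an invariant family of linear subspaces, on which $Q$ is positive definite.

In the same way, let $F$ be the set of $\zeta$ with $Q(\zeta_t)\leq0$ for all $t\geq0$. It is exactly the set of $\zeta$ for which $\zeta_t$ is bounded in the future. The form $Q$ is negative definite on $F$, and $\|d\phi_t|_F\|\leq Ce^{(\rho-k_1)t}$ for $t\geq0$.

Push forward to $v$ a $Q$-positive line at $\phi_{-j}v$, and take a limit point as $j\to\infty$. This gives a line in $E^u(v)$. Pulling back $Q$-negative hyperplanes gives a hyperplane in $F(v)$. Hence $S=E^u\oplus F$ with $\dim E^u=1$. Both bundles are closed subsets of $S$, so they are continuous.

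The flip transforms this into a splitting $S=E^s\oplus F'$ with the same estimates in reversed time. Vectors of $E^s$ decay in the future, so $E^s\subset F$. With $E^c=F\cap F'$ we get $S=E^s\oplus E^c\oplus E^u$. The estimates hold with $\lambda=\rho+k_1$ and $\mu=\rho-k_1$.
\end{proof}

\begin{proof}[Proof of Theorem D]
By compactness, $-1-\delta\leq H\leq-1$ for some $\delta<1$, and Proposition \ref{p.ph} applies. For the last statement, take the product of closed complex hyperbolic manifolds of complex dimensions $1$ and $n-1$, both with holomorphic curvature $-2$. Its holomorphic curvature lies in $[-2,-1]$. The geodesic flow of a product of two Anosov metrics is not partially hyperbolic \cite[Theorem D]{CP1}.
\end{proof}

\section{The local model}\label{s.model}

From now on we fix $c\in(\frac12,1)$ and $\delta=\frac1{2c}<1$. We take $\epsilon,\rho,\kappa,C_0$ from Proposition \ref{p.ph} with $n=2$.

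\begin{proposition}\label{p.model}
There are a $(\delta,\epsilon)$-pinched almost Hermitian four-manifold $W$, a proper function $r$ on $W$ and a number $r_0>0$ such that:
\begin{itemize}
\item[i.] $\{r\geq r_0\}$ is isomorphic to the complement of the open ball of radius $r_0$ about the origin in $\C H^2/\{\pm1\}$, and there $r$ is the distance to the origin;
\item[ii.] $r$ attains its minimum on a totally geodesic round sphere $\Sph$ whose normal bundle is $J(T\Sph)$, the manifold $W$ is diffeomorphic to this bundle, and $r-\min r$ is the distance to $\Sph$;
\item[iii.] every complete geodesic which stays in a compact subset of $W$ lies in $\Sph$.
\end{itemize}
\end{proposition}

\subsection{A quadric in the ball}\label{s.quadric}

Write $z\cdot w=\sum z_jw_j$, and give
$$Z=\{z\in\C H^3: z\cdot z=c\}$$
the induced K\"ahler metric. Its real points form a sphere $\Sph$. This sphere is $SO(3)$-invariant, hence round. It is the fixed set of complex conjugation, hence totally geodesic with normal bundle $J(T\Sph)$.

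\begin{lemma}\label{l.quadric}
The holomorphic sectional curvature of $Z$ lies in $[-1-\delta,-1]$.
\end{lemma}

\begin{proof}
The Gauss equation gives $H(v)=-1-2|\II(v,v)|^2$ for unit $v$. Let $f(z)=z\cdot z$, and let $z(s)$ be a holomorphic curve in $Z$ with velocity $v$. Its covariant acceleration in the ball is $z''+2\ip{v}{z}v/\Delta$. Since $df(v)=0$ and $z\cdot z''=-v\cdot v$, we obtain $df(\II(v,v))=-2\,v\cdot v$.

The inverse of the Hermitian matrix of $g_0$ is $\frac\Delta4(I-zz^*)$. So $|df|^2=\Delta(|z|^2-c^2)$ on $Z$. A $g_0$-unit vector has squared Euclidean norm at most $\Delta/4$, and $|z|^2\geq c$ on $Z$. Therefore
$$|\II(v,v)|^2=\frac{4|v\cdot v|^2}{\Delta(|z|^2-c^2)}\leq\frac{1-|z|^2}{4(|z|^2-c^2)}\leq\frac1{4c}. \qedhere$$
\end{proof}

Define $t_*>0$ by $c\cosh2t_*=1$. The points of $Z\setminus\Sph$ are
$$z=\sqrt c\,(\cosh t\;e_1+i\sinh t\;e_2),\qquad 0<t<t_*,\quad (e_1,e_2,e_3)\in SO(3),$$
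and $\Sph$ corresponds to $t=0$. In particular, $Z$ is an open disc bundle in $T\Sph$.

Let $\sigma_1,\sigma_2,\sigma_3$ be the left invariant forms with $de_1=\sigma_3e_2-\sigma_2e_3$ and $de_2=\sigma_1e_3-\sigma_3e_1$. They satisfy $d\sigma_i=-\sigma_j\wedge\sigma_k$ for cyclic $(i,j,k)$. We have $\Delta=1-c\cosh2t$ and
\begin{align*}
dz&=\sqrt c\,\big[(dt-i\sigma_3)(\sinh t\;e_1+i\cosh t\;e_2)+i(\sinh t\;\sigma_1+i\cosh t\;\sigma_2)e_3\big],\\
\ip{dz}{z}&=c\sinh2t\,(dt-i\sigma_3).
\end{align*}
So the metric is $dr^2+\sum f_i^2\sigma_i^2$, where $dr=f_3\,dt$ and
\begin{equation}\label{e.f}
f_1^2=\frac{4c\sinh^2t}{\Delta},\qquad f_2^2=\frac{4c\cosh^2t}{\Delta},\qquad f_3^2=\frac{4c(\cosh2t-c)}{\Delta^2}.
\end{equation}
With $\theta^0=dr$ and $\theta^i=f_i\sigma_i$, the forms $\theta^0-i\theta^3$ and $\theta^1+i\theta^2$ are of type $(1,0)$. The function $u=f_1f_2=2c\sinh 2t/\Delta$ satisfies $du/dt=f_3^2$, that is, $du/dr=f_3$.

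\subsection{Changing the end}\label{s.end}

Primes now denote derivatives in $r$. Given functions $u,w$ of $r$ with $u,u'>0$, put
$$f_1=\sqrt u\,e^{w},\qquad f_2=\sqrt u\,e^{-w},\qquad f_3=u'.$$
Consider the metric $dr^2+\sum f_i^2\sigma_i^2$, with the almost complex structure for which $\theta^0-i\theta^3$ and $\theta^1+i\theta^2$ are of type $(1,0)$. Metrics of this form are classical; see \cite{DS}. The quadric has this form, with $u$ as above and $w=\frac12\log\tanh t$. So does $(\C H^2\setminus\{0\})/\{\pm1\}$ in polar coordinates, with $u=\sinh^2(r/2)$ and $w=0$.

\begin{proof}[Proof of Proposition \ref{p.model}]
On the quadric, $dt/dr=1/f_3$ is a smooth function of $t$ near $t_*$, with a simple zero at $t_*$. Hence $t_*-t$ decays exponentially as $r\to\infty$. So do all $r$-derivatives of any function of $t$ which is smooth near $t_*$. This applies to $w$ and to
$$\frac{u'}u=\frac{\sqrt{c(\cosh2t-c)}}{c\sinh2t},$$
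whose value at $t_*$ is $1$. Thus $\log u-r$ converges. We choose the additive constant in $r$ so that the limit is $-\log4$, as it is for $\sinh^2(r/2)$.

Let $\chi:\R\to[0,1]$ be smooth, equal to $0$ on $(-\infty,1]$ and to $1$ on $[2,\infty)$. For large $L$, replace $u$ and $w$ on $\{r\geq L\}$ by
$$\log u_L=\big(1-\chi(\tfrac rL)\big)\log u+\chi(\tfrac rL)\log\sinh^2\tfrac r2,\qquad w_L=\big(1-\chi(\tfrac rL)\big)w .$$
Call the result $W$, and put $r_0=2L$. Properties i and ii are immediate.

As $L\to\infty$, uniformly on $\{r\geq L\}$, the function $\log u_L-r+\log4$ tends to zero with its first three derivatives. The function $w_L$ stays bounded, and $w_L',w_L''$ tend to zero. The structure equations of the coframe are
$$d\theta^0=0,\qquad d\theta^i=\frac{f_i'}{f_i}\,\theta^0\wedge\theta^i-\frac{f_i}{f_jf_k}\,\theta^j\wedge\theta^k .$$
Their six coefficients satisfy
\begin{gather*}
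\frac{f_1'}{f_1},\ \frac{f_2'}{f_2}=\frac{u_L'}{2u_L}\pm w_L'\to\frac12,\qquad \frac{f_3'}{f_3}=\frac{u_L''}{u_L'}\to1,\\
\frac{f_1}{f_2f_3},\ \frac{f_2}{f_3f_1}=\frac{e^{\pm2w_L}}{u_L'}\to0,\qquad \frac{f_3}{f_1f_2}=\frac{u_L'}{u_L}\to1,
\end{gather*}
and their derivatives tend to zero.

In this frame $J$ is constant. By Koszul's formula, the components of $\nabla J$ and of the curvature tensor are universal polynomials in the six coefficients and their derivatives. The coefficients of $\C H^2/\{\pm1\}$ have the same limits as $r\to\infty$. Consequently, on $\{r\geq L\}$, the tensor $\nabla J$ tends uniformly to zero and the curvature tends uniformly to that of $\C H^2$. Together with Lemma \ref{l.quadric}, this shows that $W$ is $(\delta,\epsilon)$-pinched for large $L$.

Finally, $f_i'>0$ on $W\setminus\Sph$, by (\ref{e.f}) and the limits above. There $\Hess r=\sum(f_i'/f_i)(\theta^i)^2$, which is positive definite on $\ker dr$. So $r$ is convex along every geodesic. On a complete geodesic in a compact set it is therefore constant. Positivity of the Hessian on $\ker dr$ forces this constant to be $\min r$, which proves iii.
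\end{proof}

\section{The example}\label{s.example}

\subsection{Orbifolds with distant singular points}

Write $X=\C H^2$. For a group $\Gamma$ acting on $X$, let $\Sigma$ be the set of points with nontrivial stabilizer.

\begin{proposition}\label{p.orb}
For every $R>0$ there is a cocompact discrete group $\Gamma$ of holomorphic isometries of $X$ such that $\Sigma\neq\emptyset$, distinct points of $\Sigma$ are at distance greater than $R$, and the stabilizer of each $o\in\Sigma$ is generated by the geodesic symmetry at $o$.
\end{proposition}

\begin{proof}
Let $\mathcal O=\Z[e^{\pi i/4}]$. This is a principal ideal domain, whose real elements form $\Z[\sqrt2]$. Consider the Hermitian form
$$\mathfrak h(z,z)=|z_1|^2+|z_2|^2-(1+\sqrt2)|z_3|^2,$$
and identify $X$ with its set of negative lines. The determinant of $\mathfrak h$ is a unit, and the Galois conjugate of $\mathfrak h$ is positive definite. The latter property implies that $\Gamma_0=U(\mathfrak h)\cap GL_3(\mathcal O)$ is a cocompact lattice in $U(\mathfrak h)$; see \cite{Bo}.

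For $m=2^k\geq8$, the principal congruence subgroup $\Gamma(m)$ is normal in $\Gamma_0$, has finite index, and is torsion free by Minkowski's lemma. Put
$$\iota=\operatorname{diag}(-1,-1,1),\qquad \Gamma=\Gamma(m)\cup\iota\,\Gamma(m).$$
Stabilizers in $\Gamma$ are finite, so they have order at most two. We must show that every involution $\tau\in\Gamma$ is the symmetry at a point, rather than a reflection in a complex line.

Since $\tau\equiv\iota\pmod m$, the $\mathfrak h$-orthogonal projection $P=\frac12(1+\tau)$ has entries in $\mathcal O$, and $P\equiv\operatorname{diag}(0,0,1)\pmod4$. Its rank equals its trace, so the rank is one. Write $P\mathcal O^3=\mathcal Oe$. This is an orthogonal summand of a unimodular lattice, so $s=\mathfrak h(e,e)$ is a unit of $\Z[\sqrt2]$.

Let $e_3$ be the third basis vector and write $Pe_3=\mu e$. From $Pe_3\equiv e_3\pmod 4$ we get $|\mu|^2s\equiv-(1+\sqrt2)\pmod4$. Taking norms from $\Z[\sqrt2]$ to $\Z$,
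$$\Nm(|\mu|^2)\,\Nm(s)\equiv-1\pmod4 .$$
The first factor is the norm of $\mu$ from $\mathcal O$ to $\Z$. Computing this norm through $\Z[i]$ shows that it is a sum of two squares, so it is not $-1$ modulo $4$. Hence $\Nm(s)=-1$. The conjugate of $s$ is positive, so $s<0$. Thus $\tau$ is the identity on a negative line and $-1$ on its orthogonal complement. It is therefore the symmetry at a point.

If $o\neq o'$ belong to $\Sigma$, the product of their symmetries is a nontrivial element of $\Gamma(m)$ which moves $o$ by $2\operatorname{dist}(o,o')$. Fix a compact set whose $\Gamma_0$-translates cover $X$. Only finitely many elements of $\Gamma_0$ move some point of this set by at most $2R$. For large $m$, none of them except the identity lies in $\Gamma(m)$. Since $\Gamma(m)$ is normal, it follows that $\operatorname{dist}(o,o')>R$.
\end{proof}

\subsection{The manifold and the proof of Theorem A}\label{s.M}

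Take $R>2r_0$ and $\Gamma$ as in Proposition \ref{p.orb}. In $X/\Gamma$, the balls of radius $R/2$ about the singular points are disjoint. Each is isomorphic to a ball in $\C H^2/\{\pm1\}$. Replace each ball of radius $r_0$ by a copy of $\{r\leq r_0\}\subset W$. By Proposition \ref{p.model}, we obtain a smooth closed $(\delta,\epsilon)$-pinched manifold $(M,g,J)$.

For a metric $g'$ which is $C^2$-close to $g$, the polar decomposition of $J$ gives a $g'$-orthogonal almost complex structure $J'$ which is $C^1$-close to $J$. The pair $(g',J')$ is still $(\delta,\epsilon)$-pinched. By Proposition \ref{p.ph}, the geodesic flow of $g'$ is partially hyperbolic and satisfies (\ref{e.Eu}).

The manifold $M$ is oriented by $J$. The normal bundle of each copy of $\Sph$ is isomorphic to $T\Sph$, so its self-intersection number is $\pm2$. Thus $\Sph$ is nonzero in homology, and is not null-homotopic.

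If some metric on $M$ had no conjugate points, its exponential map would be a covering $\R^4\to M$, and $\pi_2(M)$ would vanish. So every metric on $M$ has conjugate points. By Klingenberg's theorem, none is Anosov. This proves Theorem A.

Each replacement adds $2-\frac12$ to the orbifold Euler characteristic of $X/\Gamma$. The latter is a fixed positive multiple of the volume, which tends to infinity with $R$. Hence we obtain infinitely many homotopy types.

\section{Robust mixing}\label{s.mix}

It remains to prove that, for large $R$, the geodesic flow $\phi_t$ of every $g'$ close to $g$ is topologically mixing. The constants named below do not depend on $R$ or on $g'$. We choose $R$ after them, and we choose the neighborhood of $g$ last.

\subsection{An auxiliary Anosov flow}

Let $d$ be the $g_0$-distance to $\Sigma$, on $X$ and on $X/\Gamma$. The spaces $M$ and $X/\Gamma$ share the part $\{d\geq r_0\}$. On the rest of $M$ we put $d=r$. For a tangent vector, $d$ is evaluated at the foot point. The function $d$ is $2$-Lipschitz for all metrics considered.

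Using a fixed cutoff function, define a $\Gamma$-invariant metric $\tilde g$ on $X$ which equals the lift of $g'$ on $\{d\geq r_0+1\}$ and equals $g_0$ on $\{d\leq r_0\}$. It is $C^2$-close to $g_0$. We may therefore assume that $\frac12g_0\leq\tilde g\leq2g_0$ and that its curvature is at most $-\frac15$.

The group $\Gamma$ acts freely on $UX$. So the geodesic flow $\tilde\phi_t$ of $\tilde g$ is a contact Anosov flow on the closed manifold $UX/\Gamma$. The flows $\phi_t$ and $\tilde\phi_t$ have the same vector field on $\{d>r_0+1\}$.

Call a broken $g_0$-geodesic in $X$, finite or infinite, \emph{admissible} if its legs have length at least $\ell$ and it turns by at most $2\pi/3$ at each vertex. We use the local-to-global principle for quasi-geodesics and the Morse lemma \cite[III.H.1]{BH}, in the following form. There are universal constants $\ell$ and $C$ such that:

\begin{itemize}
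\item[(M)] every admissible path is a quasi-geodesic, and is at $g_0$-Hausdorff distance at most $C$ from the $\tilde g$-geodesic with the same endpoints in $X\cup\partial X$.
\end{itemize}

Put $r_1=r_0+2+2C$. An orbit, or a piece of an orbit, is \emph{safe} if it stays in $\{d\geq r_1\}$. Safe orbits belong to both flows.

\subsection{Safe orbits on strong unstable curves}

Put $C_1=C_0\sum_{j\geq0}e^{-\rho j}$.

\begin{lemma}\label{l.safe}
There is $d_0\geq r_1$ such that, whenever $d(v)\geq d_0$, the curve $W^{uu}(v)$ contains a point with safe forward orbit at distance at most $C_1$ from $v$ along the curve.
\end{lemma}

\begin{proof}
Put $r_2=r_1+2C_1$. We first prove the following claim, for a suitable $d_0\geq r_2$.

\emph{If $d(v)\geq d_0$, there are $v'\in W^{uu}(v)$ within distance one of $v$ and $t\geq1$ such that $d(\phi_sv')\geq r_2$ for $0\leq s\leq t$ and $d(\phi_tv')\geq d_0$.}

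If $d(v)\geq d_0+2$, take $v'=v$ and $t=1$. Otherwise lift to $X$. Let $o$ be the nearest point of $\Sigma$, and let $\nu=-\nabla d$ be the unit field pointing to $o$. Consider the function $F(v)=\ip{Jv}{\nu}$, and suppose first that $g'=g$. At $v=\nu$ we have
$$dF(\xi,\eta)=\ip{J\eta}{\nu}+\ip{Jv}{\nabla_\xi\nu}=-\eta_A-\xi_A\coth d .$$
On the cone $\xi_A\eta_A\geq\kappa|\zeta|^2$ this has absolute value at least $2\sqrt\kappa\,|\zeta|$.

The derivative $\nabla\nu$ is uniformly bounded on $\{d\geq1\}$. So there is $\theta\in(0,\sqrt\kappa/4)$, depending only on $\kappa$, such that $|dF(\zeta)|\geq\sqrt\kappa\,|\zeta|$ for $\zeta\in E^u(v)$ whenever $\angle(v,\nu)\leq\theta$. With room in the choice of $\theta$, this persists for $g'$ close to $g$, by (\ref{e.Eu}). On the set $\angle(v,\nu)\leq\theta$ we also have $|F|\leq2\theta$. Hence this set contains no strong unstable arc of length one. We can thus choose $v'$ within distance one of $v$ with $\angle(v',\nu)>\theta$.

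Take $d_0$ large in terms of $\theta$ and $r_2$. By comparison with curvature $-\frac14$, the $g_0$-ray in the direction $v'$ stays at distance at least $r_2+1$ from $o$. Up to time $3d_0$ it stays within $5d_0$ of $o$, and at that time its distance from $o$ is at least $d_0+1$. If $R\geq10d_0$, the other points of $\Sigma$ are further away than $o$. For $g'$ close to $g$, the $g'$-geodesic stays within distance one of this ray during $[0,3d_0]$. This proves the claim.

Now apply the claim repeatedly. We obtain times $0=s_0<s_1<\cdots$ with $s_{j+1}-s_j\geq1$, and points $v=v_0,v_1,\ldots$ of $W^{uu}(v)$, with two properties. The points $\phi_{s_j}v_j$ and $\phi_{s_j}v_{j+1}$ are within distance one along their leaf. Also $d(\phi_sv_{j+1})\geq r_2$ for $s\in[s_j,s_{j+1}]$.

By (\ref{e.Eu}), the $v_j$ converge to a point $v_\infty$ within $C_1$ of $v$. For $s\in[s_j,s_{j+1}]$, the point $\phi_sv_\infty$ is within $C_1$ of $\phi_sv_{j+1}$. So the forward orbit of $v_\infty$ is safe.
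\end{proof}

\begin{lemma}\label{l.escape}
Every nonempty open set $U\subset UM$ contains a point whose forward orbit is safe from some time on.
\end{lemma}

\begin{proof}
Let $\Lambda$ be the set of vectors whose whole orbit stays in $\{d\leq d_0\}$. For $g'=g$ it is the union of the copies of $U\Sph$, by Proposition \ref{p.model}. By compactness, for $g'$ close to $g$ it lies in any prescribed neighborhood $\mathcal N$ of this union.

Near $\Sph$ put $\psi=\frac12\operatorname{dist}(\cdot,\Sph)^2$ and $G(v)=\ip{Jv}{\nabla\psi}$, using $g$. On $U\Sph$ the function $G$ vanishes. Since $Jv$ is normal to $\Sph$, we also have there
$$dG(\xi,\eta)=\Hess\psi(\xi,Jv)=\xi_A .$$
By (\ref{e.Eu}), $|\xi_A|\geq\kappa|\zeta|$ on $E^u$. So if $\mathcal N$ is small and $g'$ is close to $g$, then $\mathcal N$ contains no strong unstable arc of length one. The set $\Lambda$ is invariant and strong unstable arcs grow, so $\Lambda$ has empty interior.

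Some orbit from $U$ therefore meets $\{d>d_0\}$. By Poincar\'e recurrence there is $v\in U$ with $d(\phi_tv)>d_0$ for arbitrarily large $t$. Apply Lemma \ref{l.safe} to such a $\phi_tv$, and flow back for time $t$. The resulting point is within $C_0C_1e^{-\rho t}$ of $v$, so it lies in $U$ if $t$ is large.
\end{proof}

\subsection{Joining safe orbits}

Put $r_3=d_0+C+2C_0(2C_1+1)$. The next lemma concerns only the metric $g_0$.

\begin{lemma}\label{l.steer}
There is $r_4>r_3$ with the following property. For all $v,v'\in UX$ with $d(v),d(v')\geq r_4$, there are $\gamma\in\Gamma$ and an admissible path in $\{d\geq r_3\}$ from the foot of $v$ to the foot of $\gamma v'$, whose initial and final directions make angles at most $\pi/4$ with $v$ and $\gamma v'$.
\end{lemma}

\begin{proof}
Write $v\leadsto v'$ when such a path exists. This relation is transitive, because concatenation creates a turn of at most $\pi/2$.

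In a complex line through $o\in\Sigma$, take a geodesic at distance $r_3+1$ from $o$. Choose $r_b$ so large that the ball $B(o,r_b)$ cuts from it a chord of length at least $\ell+1$, which meets the boundary sphere within angle $\pi/20$ of the normal. The ends of the chord are of the form $z$ and $e^{i\vartheta}z$, where $e^{i\vartheta}$ denotes the scalar rotation about $o$. By symmetry, every point $z$ of the sphere is joined to $e^{i\vartheta}z$ by such a chord.

Consider the billiard in $\{d\geq r_b\}$, modified by applying the isometry $e^{i\vartheta}$ after each reflection. This flow is $\Gamma$-equivariant, is defined almost everywhere, and preserves the Liouville measure. Insert the chord at each jump. A trajectory then becomes a broken geodesic in $\{d\geq r_3+1\}$ which turns by at most $\pi/2+\pi/20$ at each vertex. If $R\geq2r_b+\ell+1$, its interior legs have length at least $\ell+1$.

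Put $r_4=r_b+\ell+2$. Let $d(v)\geq r_4$, and let $\mathcal V$ be a small neighborhood of $v$. By Poincar\'e recurrence modulo $\Gamma$, there are arbitrarily long trajectories from $\mathcal V$ to a translate of $\mathcal V$. Their first and last legs also have length at least $\ell+1$. Moving the two endpoints slightly changes these legs and the adjacent angles only slightly. So, if $\mathcal V$ is small enough, $w\leadsto w'$ for all $w,w'\in\mathcal V$.

For $R>2r_4$ the set $\{d\geq r_4\}\subset UX$ is connected. The lemma follows by transitivity.
\end{proof}

\begin{lemma}\label{l.join}
Let $\alpha$ be a safe $\tilde g$-geodesic defined on $[0,\infty)$ or on $\R$, and let $\beta$ be a safe $\tilde g$-geodesic defined on $\R$. Then $\alpha$ is a limit of $\tilde g$-geodesics $\alpha_j$ in $\{d\geq r_0+2\}$ which start at the same point of $X\cup\partial X$ as $\alpha$ and end at $\Gamma$-translates of $\beta(+\infty)$.
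\end{lemma}

\begin{proof}
The closed balls of radius $r_4$ about the points of $\Sigma$ are disjoint. So there are $t_j\to\infty$ and $s$ with $d(\alpha(t_j)),d(\beta(s))\geq r_4$.

Take the $g_0$-geodesic from the starting point of $\alpha$ to $\alpha(t_j)$, and the $g_0$-ray from $\beta(s)$ to $\beta(+\infty)$. By (M), both lie in $\{d\geq r_1-C\}$. Lemma \ref{l.steer} joins the first to a translate of the second, and produces an admissible path in $\{d\geq r_1-C\}$.

Let $\alpha_j$ be the $\tilde g$-geodesic with the same endpoints as this path. By (M), it lies in $\{d\geq r_1-2C\}=\{d\geq r_0+2\}$ and passes within $C$ of $\alpha(t_j)$. Since $\tilde g$ has curvature at most $-\frac15$, suitable parametrizations of the $\alpha_j$ converge to $\alpha$.
\end{proof}

\subsection{A closed geodesic and its homoclinic orbits}

Apply Lemma \ref{l.steer} with $v=v'$. The translates of the resulting path by the powers of $\gamma$ form an infinite admissible path. By (M), the axis of $\gamma$ for $\tilde g$ lies in $\{d\geq r_3-C\}$. It gives a safe periodic orbit of $\phi_t$, which is hyperbolic because it is also an orbit of $\tilde\phi_t$.

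Let $p$ be a point of this orbit, and let $T$ be its least period. We write $W^s(\phi_ap)$ and $W^u(\phi_ap)$ for the three-dimensional stable and unstable manifolds of the point $\phi_ap$. Their unions over $a$ are denoted by $\mathcal W^s$ and $\mathcal W^u$. Lemmas \ref{l.escape} and \ref{l.join} show that $\mathcal W^s$ is dense in $UM$. The same argument for $-p$, followed by the flip, shows that $\mathcal W^u$ is dense.

We use the inclination lemma in the following form. If a $3$-disc crosses $\mathcal W^s$ transversally at a point of $W^s(\phi_ap)$, then its images under $\phi_{kT}$ contain discs which converge in $C^1$, as $k\to\infty$, to any given compact disc in $W^u(\phi_ap)$. The same holds in reversed time.

Call $a\in\R/T\Z$ a \emph{phase} if $W^u(p)$ crosses $\mathcal W^s$ transversally at some point of $W^s(\phi_ap)$.

\begin{lemma}\label{l.phase}
The phases are dense in $\R/T\Z$.
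\end{lemma}

\begin{proof}
Let $\mathcal G$ be the closure of the set of phases. It contains $0$, and it is closed under addition by the inclination lemma. So it is a closed subgroup of the circle. We show that it contains arbitrarily small nonzero elements.

Apply Lemma \ref{l.safe} to a point of $W^{uu}(p)$ at distance $C_1+1$ from $p$ along the leaf. We get $q\in W^{uu}(p)\setminus\{p\}$, within $2C_1+1$ of $p$, whose forward orbit is safe. Its backward orbit is safe too, by (\ref{e.Eu}) and the choice of $r_3$. In the same way there is $q'\in W^{ss}(p)\setminus\{p\}$ whose whole orbit is safe.

For $y\in W^u_{loc}(p)$ and $y'\in W^s_{loc}(p)$, the local product structure of $\tilde\phi_t$ gives a unique small number $\Theta(y,y')$ such that the local unstable manifold of $y'$ meets the local stable manifold of $\tilde\phi_{\Theta}y$. Call the intersection point $[y,y']$. The function $\Theta$ is continuous. If $y$ and $y'$ are within distance $s$ of $p$, then in local coordinates
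\begin{equation}\label{e.temp}
|\Theta(y,y')|=|\Omega(y-p,y'-p)|+o(s^2).
\end{equation}
This is the usual estimate for contact flows \cite{KB}, \cite{Li}. Indeed, the contact form vanishes along stable and unstable manifolds. By Stokes' theorem, $\pm\Theta$ is the symplectic area of the quadrilateral with vertices $p,y,[y,y'],y'$, projected along the flow. The stable and unstable bundles are continuous and complementary. So this quadrilateral has perimeter $O(s)$ and is $o(s)$-close to the parallelogram spanned by $y-p$ and $y'-p$.

The distances from $\phi_{-kT}q$ and from $\phi_{kT}q'$ to $p$ tend to zero, and the ratios of consecutive terms are bounded below. We can therefore choose from these sequences points $q_k,q_k'\to p$ at comparable distances from $p$. Their directions converge to $E^u(p)$ and $E^s(p)$, which $\Omega$ pairs nondegenerately. By (\ref{e.temp}), the numbers $\Theta(q_k,q_k')$ are nonzero for large $k$ and tend to zero.

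Fix a large $k$. By Lemma \ref{l.join}, $q_k$ is a limit of points $y\in W^u_{loc}(p)\cap W^s(\phi_ap)$ whose orbits stay in $\{d\geq r_0+2\}$; here $a$ depends on $y$. Likewise, $q'_k$ is a limit of points $y'\in W^s_{loc}(p)\cap W^u(\phi_bp)$ whose orbits stay in the same set.

The orbit of $[y,y']$ closely follows that of $y$ in the future and that of $y'$ in the past. So it stays in $\{d>r_0+\frac32\}$, and
$$[y,y']\in W^u(\phi_bp)\cap W^s(\phi_{a+\Theta(y,y')}p).$$
All three homoclinic orbits are transverse, because near them $\phi_t$ coincides with the Anosov flow $\tilde\phi_t$. Hence $a$, $-b$ and $a-b+\Theta(y,y')$ are phases. It follows that $\Theta(y,y')\in\mathcal G$. Passing to the limit gives $\Theta(q_k,q_k')\in\mathcal G$, as required.
\end{proof}

\subsection{End of the proofs of Theorem B and Corollary C}

Let $U,V\subset UM$ be nonempty and open. Choose a $3$-disc $D_U\subset U$ crossing $\mathcal W^s$ transversally at a point of some $W^s(\phi_ap)$. Choose a $3$-disc $D_V\subset V$ crossing $\mathcal W^u$ transversally at a point of some $W^u(\phi_bp)$. We may assume that $\phi_s(D_V)\subset V$ for $|s|\leq2\vartheta_0$, for some $\vartheta_0>0$. By Lemma \ref{l.phase}, there is a finite $\vartheta_0$-dense set of phases $a_1,\ldots,a_m$.

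For each $i$, the manifold $W^u(\phi_ap)$ crosses $\mathcal W^s$ transversally at a point of $\phi_{a+a_i-b}W^s(\phi_bp)$. Apply the inclination lemma to both discs. For all large $j$ and $k$, the set $\phi_{jT}(D_U)$ meets $\phi_{s-kT}(D_V)$ for some $s$ with $|s-(a+a_i-b)|<\vartheta_0$. Therefore
$$\phi_t(U)\cap V\neq\emptyset\qquad\text{whenever}\qquad |t-(j+k)T+(a+a_i-b)|\leq\vartheta_0 .$$
These intervals cover all large $t$. So $\phi_t$ is topologically mixing.

Together with section \ref{s.M}, this proves Theorem B. Corollary C follows, because the great circles of $\Sph$ are contractible closed geodesics of $g$. \qed

\section{Further remarks and questions}\label{s.further}

The positive curvature in the examples can be made small, while the holomorphic curvature stays bounded away from zero. The Gauss equation and the proof of Lemma \ref{l.quadric} give $K\leq\frac1{4c}-\frac14$ on the quadric. For large $L$, the rest of $M$ is negatively curved. This upper bound tends to zero as $c\to1$.

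Proposition \ref{p.ph} holds in every even dimension, and Lemma \ref{l.quadric} extends with the same proof. What we lack in higher dimension is a way to close up the quadric. Isolated quotient singularities of complex dimension at least three are rigid \cite{Sc}, so they cannot be smoothed as in section \ref{s.example}.

\begin{question}
Does Theorem A hold in every even dimension greater than four?
\end{question}

Theorem B shows that partial hyperbolicity does not force $\pi_2$ to vanish. We do not know whether it restricts the fundamental group.

\begin{question}
Is there a closed simply connected manifold with partially hyperbolic geodesic flow?
\end{question}

Along the closed geodesic of section \ref{s.mix}, for the metric $g$, the strong rates are $e^{\pm t}$ and the central rates are $e^{\pm t/2}$. So the strict center bunching required by the ergodicity theorem of Burns and Wilkinson \cite{BW} fails.

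\begin{question}
Are the flows of Theorem B ergodic, or stably ergodic?
\end{question}

\end{document}
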